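# Bellman–Isaacs equations on Wasserstein space with partial observation and variable common noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a comparison principle for semicontinuous Crandall–Lions viscosity solutions of the Bellman–Isaacs equation of a controlled Kushner–Stratonovich equation on $\mathcal P_2(\mathbb R^d)$. The coefficients are only Lipschitz and may be degenerate. All of them, including the sensor and the correlated noise, may depend on the state, the law and the controls. We deduce well-posedness and characterize the value function of partially observed control without using densities. We also prove comparison for nonconvex mean field Hamilton–Jacobi equations with variable common noise, a case posed as open by Daudin, Jackson and Seeger. The main tool is a doubling function built from unbalanced optimal transport that depends smoothly on finitely many Fourier modes.

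## 1. Introduction

### 1.1 The equation

Consider a signal $X$ and an observation $Y$ driven by independent Brownian motions:
$$dX=b\,ds+\sigma\,dW^1+\tau\,dW^0,\qquad dY=h\,ds+dW^0. \tag{1}$$
Let $\tau_j$ be the columns of $\tau$, and put
$$Ae=b\cdot\nabla e+\tfrac12(\sigma\sigma^\top+\tau\tau^\top):\nabla^2e,\qquad B_je=\tau_j\cdot\nabla e+h_je .$$
For Lipschitz coefficients and square-integrable $X_0$, the conditional law $\pi_s$ of $X_s$ given $Y|_{[0,s]}$ satisfies the Kushner–Stratonovich equation [FKK]
$$d\pi_s(e)=\pi_s(Ae)\,ds+\sum_j\big(\pi_s(B_je)-\pi_s(h_j)\pi_s(e)\big)\,dI^j_s,\qquad e\in C_b^\infty, \tag{2}$$
where $I$ is a Brownian motion. When $h=0$, $W^0$ is the common noise of mean field theory.

Write $\mathcal W_r$ for the Wasserstein distances, and give $\mathcal P_2=\mathcal P_2(\mathbb R^d)$ the $\mathcal W_2$ topology. Put $\langle x\rangle^2=1+|x|^2$ and $m_2(\mu)=\mu(\langle x\rangle^2)$. For a symmetric matrix $X$, write $X[\eta]=\eta\cdot X\eta$.

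A *test function* is a finite sum
$$\varphi(t,\mu)=g(t,\mu(\mathbf e))+\sum_i\vartheta_i(t)\mu(w_i).$$
Here $g(t,z),\vartheta_i,w_i$ are smooth, $\mathbf e$ is a vector of $C_b^\infty$ functions, and each $\nabla^2w_i$ is bounded. Its linear functional derivative is $\delta\varphi=D_zg\cdot\mathbf e+\sum_i\vartheta_iw_i$.

Let $a=(a_1,a_2)$ range over a product of two nonempty sets. The data are coefficients $\theta^a(x,\mu)=(b,\sigma,\tau,h)^a(x,\mu)$, real functions $H^a(x,\mu,p)$ and $F^a(\mu)$, and a number $\lambda\ge0$. We usually omit $a$. We study
$$\partial_tu+\mathcal H[u]=0\quad\text{on }[0,T)\times\mathcal P_2, \tag{3}$$
where
$$\begin{aligned}\mathcal H[\varphi]=\inf_{a_1}\sup_{a_2}\Big\{&\mu(A\,\delta\varphi)+\tfrac12\sum_jD_z^2g\big[\mu(B_j\mathbf e)-\mu(h_j)\mu(\mathbf e)\big]\\&+\mu\big(\lambda\Delta\delta\varphi+H(\cdot,\mu,\nabla\delta\varphi)\big)+F(\mu)\Big\}.\end{aligned}$$
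The first line is the generator of (2). The term $H$ arises in mean field control and zero-sum games, where each particle has its own drift control.

A *subsolution* is an upper semicontinuous $u:[0,T]\times\mathcal P_2\to[-\infty,\infty)$ with the following property: for every test function $\varphi$, we have $\partial_t\varphi+\mathcal H[\varphi]\ge0$ at each finite global maximum of $u-\varphi$ with $t<T$. *Supersolutions* are defined symmetrically. Allowing more test functions, or local extrema, only shrinks these classes, so our comparison theorems cover those definitions too.

We assume that there are $L>0$ and $r\in\{1,2\}$ such that the following hold for all $a$.

- **(A1)** $|\theta(0,\delta_0)|\le L$ and $|\theta(x,\mu)-\theta(x',\mu')|\le L(|x-x'|+\mathcal W_r(\mu,\mu'))$.
- **(A2)** Either $r=1$ and $|\tau|\le L$, or $r=2$ and $h=0$.
- **(A3)** $|F^a|\le Lm_2$, and the family $(F^a)$ is equicontinuous at each point of $\mathcal P_2$.
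- **(A4)** Either $H\equiv0$, or $\lambda>0$, $H(x,\mu,0)=0$ and
$$|H(x,\mu,p)-H(x',\mu',p')|\le L|p-p'|+L(1+|p|)\big(|x-x'|+\mathcal W_r(\mu,\mu')\big).$$

The condition $H(x,\mu,0)=0$ is a normalization, since $\mu(H(\cdot,\mu,0))$ can be moved into $F$.

### 1.2 Results

**Theorem 1 (comparison).** Assume (A1)–(A4). Let $u$ be a subsolution and $v$ a supersolution of (3), with $u\le C_0m_2$ and $v\ge-C_0m_2$ for some constant $C_0$. If $u(T,\cdot)\le v(T,\cdot)$, then $u\le v$.

**Theorem 2 (quadratic Hamiltonians).** Replace $\mathbb R^d$ by the flat torus. Assume $h=0$, $\lambda>0$, (A1) with $r=2$, and (A3). Assume also $H(x,\mu,0)=0$ and
$$|H(x,\mu,p)-H(x',\mu',p')|\le L(1+|p|+|p'|)\big(|x-x'|+|p-p'|+\mathcal W_2(\mu,\mu')\big).$$
Then the same comparison principle holds.

**Theorem 3 (well-posedness).** Assume (A1)–(A4). Let $G:\mathcal P_2\to\mathbb R$ be continuous with $|G|\le Lm_2$. Then (3) has exactly one viscosity solution $u$ with $u(T,\cdot)=G$ and $u/m_2$ bounded. It is continuous.

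**Theorem 4 (partially observed control).** Assume (A1), (A2), $H=0$ and $\lambda=0$. Suppose there is only a minimizing player, with a compact metric control set, and that $\theta^a$ is independent of $\mu$ and continuous in $a$. Let $F^a(\mu)=\mu(\mathsf f(\cdot,a))$ and $G(\mu)=\mu(\mathsf g)$, where $\mathsf f,\mathsf g$ are continuous and $|\mathsf f|,|\mathsf g|\le L\langle x\rangle^2$. Then the solution in Theorem 3 is
$$u(t,\mu)=\inf_{\mathbf a}\mathbb E^{\mathbf a}\Big[\int_0^{T-t}\mathsf f(X_s,\mathbf a_s)\,ds+\mathsf g(X_{T-t})\Big],\qquad X_0\sim\mu .$$
The infimum is over all controls of (1) that are progressively measurable with respect to $Y$, in the usual reference-measure formulation (Section 6).

Section 7 shows that the requirement $\lambda>0$ in (A4) cannot be dropped when $H\ne0$.

### 1.3 Previous work and what is new

Martini [M] proved comparison for the linear equation associated with (2), on measures supported in a compact invariant set. Extending semisolutions by $\mp\infty$ shows that Theorem 1 contains his theorem when $h$ is Lipschitz.

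For the controlled equation, Lions [L1] and Gozzi–Święch [GS] proved uniqueness in Hilbert spaces of densities. On the space of measures, Hijab [H] proved the viscosity property but not uniqueness. Uniqueness is also known for lifted or otherwise modified notions of solution [PW, BCFP, ZTZ, CKLS]. The closest comparison results on measures are the following.

- The papers [BEZ, BEHZ1, DJS] take $h=0$ and $\tau$ independent of $x$, so that the second derivative in $\mu$ is effectively finite dimensional. Daudin, Jackson and Seeger [DJS] call variable common noise "an important open question, since it seems to require a genuinely infinite-dimensional version of Ishii's lemma".
- Bayraktar, Cheung, Ekren, Qiu, Tai and Zhang [BCEQTZ] treat Bellman equations with $h=0$ and an uncontrolled $\tau(t,x)$ of class $C^{1,2}$. They use continuous solutions and a strengthened notion of supersolution.
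- Bayraktar, Ekren, He and Zhang [BEHZ2] treat one smooth uncontrolled coefficient $\tau(x,\mu)$ in dimension one. Solutions are defined through a change of variables, which they also discuss for Zakai equations.
- Wan and Xiong [WX] give a comparison theorem for a stationary Bellman equation with $h\neq0$ and bounded, law-independent Lipschitz coefficients. There $h$ and $\tau$ are uncontrolled, so the second derivative in $\mu$ enters linearly.

To my knowledge, Theorem 1 is the first Crandall–Lions comparison principle on measures in which $h$ and $\tau$ depend on both the state and the control. It needs neither convexity nor smooth coefficients, and when $H=0$ it needs no ellipticity. It allows unbounded sensors, as in the Kalman–Bucy model. Theorem 2 settles the comparison question of [DJS] under their structure condition on $H$.

We do not treat discontinuous $h$, which [M] allows. Nor do we treat volatility controlled separately for each particle, which [BCEQTZ] allows.

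### 1.4 Method

Observation reweights a measure, and $\mathcal W_2$ is not Lipschitz stable under reweighting. We therefore double variables with an unbalanced transport cost, in the sense of [LMS], regularized by entropy as in [CPSV]. We first convolve both measures with a positive trigonometric polynomial; Gaussian smoothing was used for a related purpose in [CGKPR]. The result is a smooth function of finitely many moments, so the finite-dimensional Crandall–Ishii lemma applies, in the spirit of [L2].

The main new estimate is Proposition 7. It says that this function satisfies the estimates of a synchronous coupling, with constants independent of the regularization.

## 2. Weights

For $R\ge0$ let $\zeta_R=\langle x\rangle^4/(R^2+\langle x\rangle^2)$. Then $\zeta_0=\langle x\rangle^2$ and $\zeta_R\downarrow0$ as $R\to\infty$. Uniformly in $R$,
$$|\nabla^i\zeta_R|\le C_i\langle x\rangle^{-i}\zeta_R,\qquad \langle x\rangle^2\le R^2+\zeta_R,\qquad \langle x\rangle^2\le2\zeta_R\ \text{ if }|x|\ge R. \tag{4}$$
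A subset of $\mathcal P_2$ is relatively compact exactly when $\mu(\zeta_R)\to0$ uniformly on it. A *weight* is a countable sum of nonnegative multiples of functions $\zeta_R$.

The function $\zeta_R/\langle x\rangle^2$ is nondecreasing in $\langle x\rangle$. Chebyshev's association inequality therefore gives $m_2(\mu)\,\mu(\zeta_R/\langle x\rangle^2)\le\mu(\zeta_R)$. Also $|\theta(x,\nu)|\le C(\langle x\rangle+m_2(\nu)^{1/2})$. Hence there is $\beta$, independent of $R$ and $a$, such that
$$\mu\big(|A\zeta_R|+\lambda|\Delta\zeta_R|+L|\nabla\zeta_R|\big)\le\beta\mu(\zeta_R) \tag{5}$$
whenever the coefficients of $A$ are evaluated at a law $\nu$ with $m_2(\nu)\le2m_2(\mu)$.

The next lemma adapts the Borwein–Preiss iteration [BP].

**Lemma 5.** Let $Q$ be upper semicontinuous on $[0,T]\times\mathcal P_2$ with $\sup Q=0$, and let $\epsilon>0$. There is a weight $w=\epsilon\sum_{j\ge1}2^{-j}\zeta_{R_j}$ such that $Q-\mu(w)$ attains its maximum, and this maximum is at least $-\epsilon$.

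*Proof.* Put $Q_0=Q$ and $Q_j=Q_{j-1}-\epsilon2^{-j}\mu(\zeta_{R_j})$. At stage $j$, choose first $(t_j,\mu_j)$ and then $R_j$ so that $Q_j(t_j,\mu_j)\ge\sup Q_{j-1}-\epsilon4^{-j}$. For $l\ge j$,
$$Q_j(t_l,\mu_l)\ge Q_l(t_l,\mu_l)\ge\sup Q_{j-1}-2\epsilon4^{-j}.$$
Thus $\mu_l(\zeta_{R_j})\le2^{1-j}$, and the sequence has a limit point. At that point $Q_j\ge\sup Q_{j-1}-2\epsilon4^{-j}$ for every $j$. Let $j\to\infty$. ∎

By (4), this $\mu(w)$ is a test function.

## 3. The doubling function

### 3.1 Construction

Let $\mathcal M$ be the cone of nonzero finite positive measures on $\mathbb R^d$ with finite second moment. Write $|\mu|$ for the mass and $\hat\mu=\mu/|\mu|$. Primes always denote a second copy of an object.

Fix $R\ge1$. Let $\mathbb T=(\mathbb R/2\pi R\mathbb Z)^d$ with normalized Haar measure, and identify functions on $\mathbb T$ with periodic functions on $\mathbb R^d$. Set
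$$c(\xi)=2R^2\sum_i\big(1-\cos(\xi_i/R)\big).$$
This is a squared chordal distance, so $\sqrt c$ is subadditive. Moreover,
$$|\nabla c|^2\le4c,\qquad\nabla^2c\le2I,\qquad|x-x'|^2\le3c(x-x')+8\zeta_R(x)+8\zeta_R(x'). \tag{6}$$
In the last inequality, the first term suffices if $|x|,|x'|\le R$. Otherwise use (4).

Let $K$ be the probability density on $\mathbb T$ proportional to $\prod_i(2+\cos(\xi_i/R))^n$. Take $n$ so large that
$$\int cK\le R^{-2},\qquad\int\Big|g-\int gK\Big|K\le R^{-2}\int|\nabla g|K \tag{7}$$
for all smooth vector-valued $g$.

The first condition holds for large $n$ because $K$ concentrates at $0$. For the second, let $K_1$ be the one-dimensional factor. Since $2+\cos(y/R)$ is positive and strictly decreasing on $[0,\pi R]$,
$$\epsilon_n:=\sup_{0\le y\le\pi R}\int_y^{\pi R}\frac{K_1(y')}{K_1(y)}\,dy'\longrightarrow0 .$$
Fubini's theorem gives $\int|g-g(0)|K_1\le\epsilon_n\int|\partial g|K_1$. Averaging one coordinate at a time then gives the second inequality of (7) with constant $2d\epsilon_n$.

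Let $\mathbf e=(1,e_1,\dots)$ be the real Fourier basis of degree at most $n$ in each variable. Then $K*\mu=\rho_z$ is a linear function of $z=\mu(\mathbf e)$, and $\int\rho_z=z_0=|\mu|$. The open cone $\mathcal O=\{z:\rho_z>0\}$ contains $\mu(\mathbf e)$ for every $\mu\in\mathcal M$.

Put $\Lambda=1$ if $r=1$, and $\Lambda=R^6$ if $r=2$. Below, finitely many constants $C_K\ge1$ occur that depend only on $K$ and the dimensions. Fix $\kappa>0$ with $\kappa C_K\le R^{-4}$ for all of them.

For $z,z'\in\mathcal O$, write $\rho=\rho_z$, $\rho'=\rho_{z'}$ and $m=z_0+z_0'$. For a positive continuous function $q(\xi,\xi')$ with marginals $q_1,q_2$, define
$$J(q;z,z')=\iint c(\xi-\xi')q+\frac\Lambda2\int\frac{(q_1-\rho)^2}{\rho}+\frac\Lambda2\int\frac{(q_2-\rho')^2}{\rho'}+\kappa\iint\Big(q\log\frac qm-q+m\Big).$$
All four terms are nonnegative. Set
$$\phi(z,z')=\inf_qJ(q;z,z'),\qquad\Phi(\mu,\mu')=\phi(\mu(\mathbf e),\mu'(\mathbf e)),\qquad\Psi=\Phi+\mu(\zeta_R)+\mu'(\zeta_R).$$

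**Lemma 6.** The function $\phi$ is smooth and positively one-homogeneous on $\mathcal O^2$. The infimum is attained at a smooth $q$. With
$$s=q_1/\rho,\qquad s'=q_2/\rho',\qquad f=\Lambda(1-s),\qquad f'=\Lambda(1-s'),$$
the minimizer satisfies
$$f(\xi)+f'(\xi')=c(\xi-\xi')+\kappa\log(q/m). \tag{8}$$
Furthermore,
$$(|\mu|-|\mu'|)^2\le2m\,\Phi(\mu,\mu'),\qquad\Phi(\mu,\mu)\le5R^{-2}\ \text{ for }\mu\in\mathcal P_2. \tag{9}$$

*Proof.* The function $\ell(y)=y-\kappa\log(1-y/\Lambda)$ is a convex diffeomorphism from $(-\infty,\Lambda)$ onto $\mathbb R$, with derivative $\dot\ell(y)=1+\kappa/(\Lambda-y)$. Consider the equation
$$\ell(f(\xi))=\kappa\log\frac{\rho(\xi)}m-\kappa\log\int e^{(f'(\xi')-c(\xi-\xi'))/\kappa}\,d\xi' \tag{10}$$
together with its counterpart for $f'$.

On the closed set $\{f,f'\le\Lambda\}\subset C(\mathbb T)^2$, the right side of (10) is $1$-Lipschitz and at least $\kappa\log\min(\rho/m)-\Lambda$. The inverse $\ell^{-1}$ is a strict contraction on every half-line $[y_0,\infty)$. So the system is a fixed-point problem for a strict contraction, and its solution lies in the interior of that set. By the implicit function theorem, the solution depends smoothly on $(z,z')$. By (10), it is smooth in $\xi$.

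Define $q$ by (8). Then the system says $q_1=(1-f/\Lambda)\rho$ and $q_2=(1-f'/\Lambda)\rho'$. Thus (8) is the Euler–Lagrange equation of the convex functional $J$. Hence $q$ is a minimizer and $\phi$ is smooth. Homogeneity follows from that of $J$.

The first bound in (9) is Cauchy–Schwarz applied to $|\mu|-|\mu'|=\int(1-s)\rho-\int(1-s')\rho'$. For the second, test $J$ with $\int K(\xi-x)K(\xi'-x)\,\mu(dx)$. Both marginals equal $\rho$, the transport term is at most $4R^{-2}$, and the entropy term is at most $\kappa C_K$. ∎

### 3.2 The main estimate

**Proposition 7.** Let $\mu,\mu'\in\mathcal M$ have masses in $[\frac12,2]$, with $m_2(\mu),m_2(\mu')\le M$ and $\Phi(\mu,\mu')\le\frac1{64}$. Evaluate the derivatives of $\phi$ at $(\mu(\mathbf e),\mu'(\mathbf e))$, and put $\chi=D_z\phi\cdot\mathbf e$ and $\chi'=D_{z'}\phi\cdot\mathbf e$. Evaluate unprimed coefficients at $(x,\hat\mu)$ and primed ones at $(x',\hat\mu')$, with the same control $a$.

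There are $C$ and $R_0$, depending only on $M,L,\lambda$ and the dimensions, such that for all $R\ge R_0$, all $a$ and all $k\ge1$:

**(a)** $\mathcal W_r(\hat\mu,\hat\mu')^2\le C\Psi$.

**(b)** $\mu(A\chi)+\mu'(A'\chi')+\frac12\sum_jD^2\phi\big[(\mu(B_j\mathbf e),\mu'(B_j'\mathbf e))\big]\le C\Psi$.

**(c)** $\lambda k\big(\mu(\Delta\chi)+\mu'(\Delta\chi')\big)+\mu\big(H(\cdot,\hat\mu,k\nabla\chi)\big)-\mu'\big(H(\cdot,\hat\mu',-k\nabla\chi')\big)\le C(k\Psi+\sqrt\Psi)$.

*Proof.* We repeatedly use $R^{-2}\le2\Psi$. Each estimate for unprimed objects has a primed counterpart.

**Step 1: the potentials.** We have $\|\log(\rho/m)\|_{C^2}\le C_K$. So (10) gives $\ell(f)\ge-2\Lambda$. Since $\ell(y)\le y$ for $y\le0$, it follows that $f\ge-2\Lambda$. Hence
$$0<s\le3,\qquad\iint q\le6. \tag{11}$$

Let $\mathbb E_\xi$ and $\operatorname{Cov}_\xi$ refer to the probability density $q(\xi,\cdot)/q_1(\xi)$. Differentiating (10) gives
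$$\dot\ell(f)\nabla f=\kappa\nabla\log\rho+\mathbb E_\xi\nabla c, \tag{12}$$
$$\dot\ell(f)\nabla^2f+\ddot\ell(f)\nabla f\otimes\nabla f=\kappa\nabla^2\log\rho+\mathbb E_\xi\nabla^2c-\kappa^{-1}\operatorname{Cov}_\xi(\nabla c).$$
Since $\dot\ell\ge1$ and $\ddot\ell\ge0$, (6) yields
$$\int|\nabla f|^2q_1\le C\Psi,\qquad\nabla^2f\le3I. \tag{13}$$

Differentiating $J$ in $z$ at the minimizer gives $\chi=K*P+\text{constant}$, where $P=\frac\Lambda2(1-s^2)$. Note that
$$\nabla P=s\nabla f,\qquad\nabla^2P=s\nabla^2f-\Lambda\nabla s\otimes\nabla s\le9I. \tag{14}$$

**Step 2: a coupling, and the proof of (a).** Define probability measures $\mu_\xi(dx)=K(\xi-x)\mu(dx)/\rho(\xi)$, and set
$$\Gamma(d\xi,d\xi',dx,dx')=q(\xi,\xi')\,\mu_\xi(dx)\,\mu'_{\xi'}(dx')\,d\xi\,d\xi'.$$
The $(\xi,x)$-marginal of $\Gamma$ is $s(\xi)K(\xi-x)\,d\xi\,\mu(dx)$. By (7) and (11),
$$\int c(\xi-x)\,d\Gamma\le6R^{-2},\qquad\int\zeta_R(x)\,d\Gamma\le3\mu(\zeta_R).$$
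Also $\int c(\xi-\xi')\,d\Gamma\le\Phi$. Subadditivity of $\sqrt c$ and (6) now give
$$\int|x-x'|^2\,d\Gamma\le C\Psi. \tag{15}$$

The $x$-marginal of $\Gamma$ is $\gamma=(K*s)\mu$. By Jensen's inequality,
$$\mu\big((K*s-1)^2\big)\le\int(s-1)^2\rho\le2\Phi/\Lambda.$$
Hence $|\gamma|\ge\frac14$, and $\hat\gamma=(1+\upsilon)\hat\mu$ with $|\upsilon|\le C$ and $\hat\mu(\upsilon^2)\le C\Phi/\Lambda$. Leaving the common mass in place gives
$$\mathcal W_r(\hat\mu,\hat\gamma)^r\le2\hat\mu(|x|^r|\upsilon|).$$
If $r=1$, this is at most $C\sqrt\Phi$. If $r=2$, then by (4) it is at most $CR^2\sqrt{\Phi/R^6}+C\mu(\zeta_R)\le C\Psi$.

The normalized measure $\Gamma$ couples $\hat\gamma$ and $\hat\gamma'$, so (15) and the triangle inequality prove (a). By (A1), we also obtain
$$\int|\theta-\theta'|^2\,d\Gamma\le C\Psi. \tag{16}$$

**Step 3: proof of (b).** For a function $g(x)$, write $\bar g(\xi)=\mu_\xi(g)$, and similarly for primed functions. Then
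$$\|\bar g\|_{C^2}\le C_K\,\mu(|g|). \tag{17}$$
Let $\Sigma=(\sigma,\tau)$, and let $D=(\nabla_\xi,\nabla_{\xi'})$. On $\mathbb T^2$ define
$$\mathsf a=\iint\binom{\Sigma}{\Sigma'}\binom{\Sigma}{\Sigma'}^{\!\top}d\mu_\xi\,d\mu'_{\xi'},\qquad\mathsf L=(\bar b,\bar b')\cdot D+\tfrac12\mathsf a:D^2,\qquad\mathbf t_j=(\bar\tau_j,\bar\tau'_j).$$
Jensen's inequality gives $\mathsf a\ge\sum_j\mathbf t_j\mathbf t_j^\top$. Put
$$I_j=\Lambda\int\rho\,(\bar\tau_j\cdot\nabla s)^2+\Lambda\int\rho'(\bar\tau_j'\cdot\nabla s')^2+\kappa\iint\frac{(\mathbf t_j\cdot Dq)^2}q .$$
These terms need not be small, but they cancel between the first-order and second-order parts of (b).

*First-order part.* By (14),
$$\mu(A\chi)+\mu'(A'\chi')=\iint q\,\mathsf L(f+f')-\frac\Lambda2\int\rho\,\overline{\Sigma\Sigma^\top}[\nabla s]-\frac\Lambda2\int\rho'\,\overline{\Sigma'\Sigma'^\top}[\nabla s'].$$
Insert (8) and use $q\,\mathsf L\log q=\mathsf Lq-\mathsf a[Dq]/(2q)$. With $\mathsf L^*$ the formal adjoint, we get
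$$\mu(A\chi)+\mu'(A'\chi')\le\iint q\,(\mathsf Lc+\kappa\mathsf L^*1)-\frac12\sum_jI_j. \tag{18}$$

*Second-order part.* The direction $\eta_j=(\mu(B_j\mathbf e),\mu'(B'_j\mathbf e))$ corresponds to the variations
$$\dot\rho=-\operatorname{div}(\bar\tau_j\rho)+\bar h_j\rho,\qquad\dot\rho'=-\operatorname{div}(\bar\tau'_j\rho')+\bar h'_j\rho',\qquad\dot m=\mu(h_j)+\mu'(h'_j).$$
Choose $\dot q=-\operatorname{div}(\mathbf t_jq)+\bar h_j(\xi)q$. As a function of $\epsilon$, $J(q+\epsilon\dot q;(z,z')+\epsilon\eta_j)$ touches $\phi((z,z')+\epsilon\eta_j)$ from above at $\epsilon=0$. Comparing second derivatives gives
$$D^2\phi[\eta_j]\le\Lambda\int\frac{(\dot q_1-s\dot\rho)^2}\rho+\Lambda\int\frac{(\dot q_2-s'\dot\rho')^2}{\rho'}+\kappa\iint\frac{(\dot q-q\dot m/m)^2}q .$$
Put $\omega_j=\bar h_j(\xi)-\bar h_j'(\xi')$ and $E_j=\bar h_j-\operatorname{div}\mathbf t_j-\dot m/m$. Then
$$\begin{aligned}\dot q_1-s\dot\rho&=-\rho\,\bar\tau_j\cdot\nabla s,\\ \dot q_2-s'\dot\rho'&=-\rho'\,\bar\tau'_j\cdot\nabla s'+\textstyle\int\omega_jq\,d\xi,\\ \dot q-q\dot m/m&=-\mathbf t_j\cdot Dq+E_jq.\end{aligned}$$
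Expand the squares. By (11), $(\int\omega_jq\,d\xi)^2\le3\rho'\int\omega_j^2q\,d\xi$. By (8), $-\Lambda\nabla s'=\nabla_{\xi'}c+\kappa\nabla_{\xi'}q/q$. Integrating by parts in the cross terms that contain derivatives of $q$, we obtain
$$\begin{aligned}D^2\phi[\eta_j]\le I_j&+\iint q\,\big(2\omega_j\bar\tau'_j\cdot\nabla_{\xi'}c+3\Lambda\omega_j^2\big)\\&+\kappa\iint q\,\big(E_j^2+2\operatorname{div}(E_j\mathbf t_j)-2\operatorname{div}_{\xi'}(\omega_j\bar\tau'_j)\big).\end{aligned} \tag{19}$$

Add half of (19), summed over $j$, to (18). The $I_j$ cancel, and three kinds of terms remain.

- The terms with a factor $\kappa$ are at most $C\kappa C_K\le C\Psi$, by (11) and (17).
- By (6), $\mathsf Lc\le c+\iint(|b-b'|^2+|\Sigma-\Sigma'|^2)\,d\mu_\xi\,d\mu'_{\xi'}$. So $\iint q\,\mathsf Lc\le C\Psi$ by (16).
- The first integral in (19) vanishes if $r=2$. If $r=1$, then $\Lambda=1$ and $|\bar\tau'_j|\le L$. The integral is then at most $C\iint q(c+\omega_j^2)\le C\Psi$, by (16).

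This proves (b).

**Step 4: proof of (c).** Let
$$\mathcal D=-\mu(\Delta\chi)-\mu'(\Delta\chi')=-\int\rho\,\Delta P-\int\rho'\Delta P'.$$
By (8), $\kappa(\nabla_\xi+\nabla_{\xi'})q=q(\nabla f+\nabla f')$. Using (14) and integrating by parts, we find
$$\mathcal D=\frac1\Lambda\int\rho|\nabla f|^2+\frac1\Lambda\int\rho'|\nabla f'|^2+\frac1\kappa\iint q\,|\nabla f+\nabla f'|^2\ \ge0. \tag{20}$$
This proves (c) if $H=0$.

Otherwise $\lambda>0$. The upper bound in (14) gives $|\nabla^2P|\le18d-\Delta P$. Therefore
$$\int\rho|\nabla^2P|+\int\rho'|\nabla^2P'|\le C+\mathcal D. \tag{21}$$
Put $H_k(x,p)=k^{-1}H(x,\hat\mu,kp)$. This function is $L$-Lipschitz in $p$ and vanishes at $p=0$, so $|H_k(x,sp)-sH_k(x,p)|\le2L|s-1||p|$. Since $\nabla\chi=K*\nabla P$, we can apply (7) to $\nabla P(x+\cdot)$ and integrate in $\mu(dx)$. With $\nabla P=s\nabla f$, this gives
$$\Big|\mu\big(H_k(\cdot,\nabla\chi)\big)-\int H_k(x,\nabla f(\xi))\,d\Gamma\Big|\le LR^{-2}\int\rho|\nabla^2P|+2L\int\rho\,|s-1||\nabla f|.$$
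The same holds for $H_k'$, $-\nabla\chi'$ and $-\nabla f'$. Next, (A4), (a), (13), (15) and (20) give
$$\int\big(H_k(x,\nabla f)-H'_k(x',-\nabla f')\big)\,d\Gamma\le L\sqrt{6\kappa\mathcal D}+C(\Psi+\sqrt\Psi/k).$$
Using (21), the left side of (c), divided by $k$, is thus at most
$$-\lambda\mathcal D+C(\Psi+\sqrt\Psi/k)+2L\mathcal E, \tag{22}$$
where
$$\mathcal E=R^{-2}(C+\mathcal D)+\sqrt{6\kappa\mathcal D}+\int\rho\,|s-1||\nabla f|+\int\rho'|s'-1||\nabla f'|.$$
By (20), each of the last two integrals is at most $\sqrt{2\Phi/\Lambda}\,\sqrt{\Lambda\mathcal D}$. For large $R$, Young's inequality gives $2L\mathcal E\le\lambda\mathcal D+C\Psi$. This proves (c). ∎

## 4. Comparison

### Proof of Theorem 1

Suppose that $u>v$ somewhere, and take $\beta$ from (5). Choose $\alpha>0$ small and $R_k\ge k^2$ increasing rapidly, and put $w_k=\sum_{i\le k}i\zeta_{R_i}$ for $k\le\infty$. We can make these choices so that
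$$S_\infty:=\sup_{t,\mu}\big\{(u-v)(t,\mu)-\alpha(T-t)-2e^{-\beta t}\mu(w_\infty)\big\}>0 .$$
On $[0,T]\times\mathcal M$ define
$$U_k=|\mu|\,u(t,\hat\mu)-e^{-\beta t}\mu(w_k),\qquad V_k=|\mu|\,v(t,\hat\mu)+e^{-\beta t}\mu(w_k).$$
By (4) and the growth assumption, there is $C_1$ such that for all large $k$,
$$\max(U_k,-V_k)\le C_1|\mu|-\tfrac12e^{-\beta T}\mu(w_k). \tag{23}$$

Let $\Phi_k,\Psi_k$ be the functions of Section 3 with $R=R_k$. Define
$$\Theta_k=U_k(t,\mu)-V_k(t',\mu')-k\Phi_k(\mu,\mu')-|\mu|\big(k(t-t')^2+\alpha(T-t)\big).$$
This function is one-homogeneous in $(\mu,\mu')$. Let $S_k$ be its supremum under the constraint $|\mu|+|\mu'|=2$. By (9) and (23), $S_\infty-5k^{-3}\le S_k\le2C_1$.

Call $(t,\mu,t',\mu')$ *$k$-good* if $\big||\mu|+|\mu'|-2\big|\le1/k$ and $\Theta_k\ge S_k-1/k$ there.

**Step 1: good points.** We claim that every sequence of $k$-good points with $k\to\infty$ has a subsequence along which
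$$|\mu|,|\mu'|\to1,\qquad(t,\hat\mu),(t',\hat\mu')\to(t_*,\mu_*)\ \text{ with }t_*<T,\qquad k\Psi_k\to0. \tag{24}$$

By (23), the quantities $\mu(w_k)$, $\mu'(w_k)$, $k\Phi_k$ and $k|\mu|(t-t')^2$ are bounded. By (9), the masses tend to $1$. Since $(\mu+\mu')(\zeta_{R_i})\le C/i$ for $i\le k$, the normalized measures form relatively compact sequences. As $\Psi_k=O(1/k)$, Proposition 7(a) gives a common limit $(t_*,\mu_*)$ along a subsequence.

For $i<k$ we have $w_k\ge w_i+k\zeta_{R_k}$. Semicontinuity therefore gives
$$S_\infty+e^{-\beta T}\limsup k\Psi_k\le(u-v)(t_*,\mu_*)-\alpha(T-t_*)-2e^{-\beta t_*}\mu_*(w_i).$$
As $i\to\infty$, the limit of the right side is at most $S_\infty$. Hence $k\Psi_k\to0$. Also $(u-v)(t_*,\mu_*)>0$, which forces $t_*<T$. This proves (24).

It follows that, for large $k$, all $k$-good points have times bounded away from $T$. They also satisfy the hypotheses of Proposition 7 with $M$ independent of $k$.

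**Step 2: reduction to finite dimension.** Fix such a $k$, with its $\mathbf e$, $\mathcal O$ and $\phi$. On $[0,T]\times\mathcal O$, let $\mathsf U$ be the upper semicontinuous envelope of
$$(t,z)\mapsto\sup\{U_k(t,\mu):\mu(\mathbf e)=z\}.$$
Let $\mathsf V$ be the lower semicontinuous envelope of the corresponding infimum of $V_k$. Both are one-homogeneous in $z$. Put
$$\psi=k\phi(z,z')+z_0\big(k(t-t')^2+\alpha(T-t)\big)+\tfrac12S_k(z_0+z_0').$$
By homogeneity, $\mathsf U(t,z)-\mathsf V(t',z')-\psi\le0$. Equality holds at a limit point $(\bar t,\bar z,\bar t',\bar z')$ of the image of a maximizing sequence for $S_k$. Here $\bar t,\bar t'<T$, and $\bar z,\bar z'\in\mathcal O$ because $K*\mu\ge|\mu|\min K$.

We apply the Crandall–Ishii lemma [CIL, Theorem 3.2]. It holds on locally compact sets, so infinite values are removed by restricting to $\{\mathsf U\ge\mathsf U(\bar t,\bar z)-1\}$ and $\{\mathsf V\le\mathsf V(\bar t',\bar z')+1\}$. For each $\epsilon>0$, it gives elements of the closed semijets
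$$(\partial_t\psi,D_z\psi,X)\in\bar J^{2,+}\mathsf U(\bar t,\bar z),\qquad(-\partial_{t'}\psi,-D_{z'}\psi,X')\in\bar J^{2,-}\mathsf V(\bar t',\bar z'),$$
where we record only the $z$-block of each matrix, such that
$$X[\eta]-X'[\eta']\le kD^2\phi(\bar z,\bar z')[(\eta,\eta')]+\epsilon(|\eta|^2+|\eta'|^2). \tag{25}$$

**Step 3: from jets to measures.** For $\mu\in\mathcal M$, with coefficients evaluated at $\hat\mu$, define
$$\mathcal G(\mu,p,X)=\inf_{a_1}\sup_{a_2}\Big\{\mu\big((A+\lambda\Delta)(p\cdot\mathbf e)+H(\cdot,\hat\mu,\nabla(p\cdot\mathbf e))\big)+\tfrac12\sum_jX[\mu(B_j\mathbf e)]+|\mu|F(\hat\mu)\Big\}.$$
This function is nondecreasing in $X$. It is Lipschitz in $(p,X)$, uniformly when $|\mu|$ and $m_2(\hat\mu)$ are bounded.

*Claim.* Let $(p_t,p,X)\in\bar J^{2,+}\mathsf U(\bar t,\bar z)$ at any point with $\bar t<T$. Then there are $(t_l,\mu_l)$ such that
$$\big(t_l,\mu_l(\mathbf e),U_k(t_l,\mu_l)\big)\to\big(\bar t,\bar z,\mathsf U(\bar t,\bar z)\big),\qquad\liminf_l\big(p_t+\mathcal G(\mu_l,p,X)\big)\ge0 .$$

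By (23), the stated convergence bounds $m_2(\mu_l)$. A diagonal argument thus reduces the claim to the jet of a smooth function $g$ that touches $\mathsf U$ locally from above. Since $\mathsf U$ is linear on the ray through $\bar z$, we have $p\cdot\bar z=g(\bar t,\bar z)$ and $X[\bar z]\ge0$. After adding a small multiple of $|z-\bar z|^2$, we may assume $X[\bar z]>0$.

Put $N(z)=\bar z\cdot Xz/X[\bar z]$. The homogeneous function $N(z)\,g(t,z/N(z))$ also touches $\mathsf U$ from above. It has the same first derivatives as $g$ at $(\bar t,\bar z)$, and its Hessian in $z$ is
$$X[\eta-N(\eta)\bar z]=X[\eta]-N(\eta)^2X[\bar z]\le X[\eta].$$
So we may assume that $g$ is homogeneous, and then $X\bar z=0$. Since $\mathcal G(y\mu,p,X)=y\,\mathcal G(\mu,p,yX)$ for $y>0$, we may also assume $\bar z_0=1$.

On $\{z_0=1\}$ we have $\mathsf U\le C_1$. We can therefore modify $g$, keeping its second-order jet at $(\bar t,\bar z)$, so that it is globally smooth and
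$$g\ge\mathsf U+|t-\bar t|^4+|z-\bar z|^4\quad\text{on }\{z_0=1\}.$$
The function $Q=U_k(t,\mu)-g(t,\mu(\mathbf e))$ has supremum $0$ on $[0,T]\times\mathcal P_2$. Lemma 5 with parameter $1/l$ gives weights $w^l$ and maximizers $(t_l,\mu_l)$ with $Q(t_l,\mu_l)\ge-1/l$ and $\mu_l(w^l)\le1/l$. These points have the required convergence.

Apply the subsolution inequality at $(t_l,\mu_l)$ to the test function
$$g(t,\mu(\mathbf e))+e^{-\beta t}\mu(w_k)+\mu(w^l).$$
By (5), the total contribution of the second term is nonpositive, and that of the third is at most $\beta/l$. The corrections $\mu_l(h_j)\mu_l(\mathbf e)$ in $\mathcal H$ disappear in the limit, uniformly in $a$, because $D_z^2g\,\mu_l(\mathbf e)\to X\bar z=0$. This proves the claim. The symmetric statement holds for $\mathsf V$.

**Step 4: conclusion.** Apply the claim to both jets from Step 2. The resulting points $(t_l,\mu_l,t_l',\mu_l')$ are $k$-good for large $l$. Since $\partial_t\psi+\partial_{t'}\psi=-\alpha\bar z_0$,
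$$\alpha/2\le\mathcal G(\mu_l,D_z\psi,X)-\mathcal G(\mu'_l,-D_{z'}\psi,X')+o(1).$$

The function $D_z\psi\cdot\mathbf e$ differs from $kD_z\phi\cdot\mathbf e$ by a constant, which does not affect $\mathcal G$. The same holds for $z'$. For fixed $k$, the quantities $\mu(|A\mathbf e|)$ and $\mu(|B_j\mathbf e|)$ are bounded over all controls and all $k$-good points. So, with an error $o(1)$, we may evaluate the derivatives of $\phi$ at $(\mu_l(\mathbf e),\mu_l'(\mathbf e))$.

Bound the difference of the two inf-sups by the supremum of the differences. Then use (25) and Proposition 7(b),(c). Taking $\epsilon$ small and then $l$ large, we find a $k$-good point at which
$$\frac\alpha2\le C\big(k\Psi_k+\sqrt{\Psi_k}\big)+\sup_a\big||\mu|F^a(\hat\mu)-|\mu'|F^a(\hat\mu')\big|+\frac1k ,$$
with $C$ independent of $k$. By (24) and (A3), the right side tends to $0$ along a subsequence. This is a contradiction. ∎

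### Proof of Theorem 2

Rescale so that the period is $2\pi$. In Section 3, keep $\mathbb T$ and $c$ fixed as for $R=1$, but choose $K$, $\kappa$ and $\Lambda=R^6$ in terms of $R$ as before. Replace $\zeta_R$ by the constant $R^{-2}$, and read $|x-x'|$ as the distance on the torus. The state space is compact, so Lemma 5 is unnecessary and $u,-v$ are bounded above. In the proof of Proposition 7(a), use $\mathcal W_2(\hat\mu,\hat\gamma)^2\le C\hat\mu(|\upsilon|)\le CR^{-3}$.

The weights now have zero gradient, so the global Lipschitz bound in $p$ matters only in Proposition 7(c). By (12), $|\nabla f|,|\nabla f'|\le C$. Thus $H$ is evaluated there only at $|p|\le Ck$, where it is $Ck$-Lipschitz in $p$. Consequently (22) holds with $Ck\mathcal E$ in place of $2L\mathcal E$.

Since $\int\rho|s-1|\le CR^{-3}$ and $\kappa\le R^{-4}$, we have $\mathcal E\le CR^{-2}(1+\mathcal D)$. For $R=R_k\ge k^2$ and large $k$, it follows that $Ck\mathcal E\le\lambda\mathcal D+Ck^{-3}$. So (c) holds with an additional error $Ck^{-2}$, and the proof of Theorem 1 gives the same contradiction. ∎

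## 5. Existence: proof of Theorem 3

We follow the method of Barles and Souganidis [BS], using weights to restore compactness.

**The scheme.** Let $y$ range over Borel vector fields of linear growth, and $\mathsf n$ over Borel vector fields with $|\mathsf n|\le L$. For a vector field $p$ of linear growth, (A4) gives the standard max-min formula
$$\mu(H(\cdot,\mu,p))=\sup_y\inf_{\mathsf n}\mu\big(H(\cdot,\mu,y)+\mathsf n\cdot(p-y)\big). \tag{26}$$

Given $\mu,a,\mathsf n$ and a small step $\varepsilon$, run (1) from $X_0\sim(\mathrm{id}+\varepsilon\mathsf n)_\#\mu$ with the frozen coefficients $\theta^a(\cdot,\mu)$. Add an independent noise $\sqrt{2\lambda}\,dW^2$ to the signal, and let $\pi_s$ be the filter. For $\Xi:\mathcal P_2\to\mathbb R$ with $\Xi/m_2$ bounded, set
$$\mathcal S_\varepsilon\Xi(\mu)=\inf_{a_1}\sup_{a_2}\sup_y\inf_{\mathsf n}\big\{\varepsilon F(\mu)+\varepsilon\mu\big(H(\cdot,\mu,y)-\mathsf n\cdot y\big)+\mathbb E^*\Xi(\pi_\varepsilon)\big\},$$
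where $\mathbb E^*$ is outer expectation. After enlarging $\beta$, the scheme has three properties.

- **(S1)** If $\Xi\le\Xi'+c_0+\mu(w)$ for a constant $c_0$ and a weight $w$, then $\mathcal S_\varepsilon\Xi\le\mathcal S_\varepsilon\Xi'+c_0+e^{\beta\varepsilon}\mu(w)$.
- **(S2)** $|\mathcal S_\varepsilon\varphi-\varphi|\le C_\varphi\varepsilon m_2$ for every time-independent test function $\varphi$.
- **(S3)** For every test function, as $(\varepsilon,t,\mu)\to(0,t_0,\mu_0)$,
$$\varepsilon^{-1}\big(\mathcal S_\varepsilon[\varphi(t+\varepsilon,\cdot)](\mu)-\varphi(t,\mu)\big)\to(\partial_t\varphi+\mathcal H[\varphi])(t_0,\mu_0).$$

For $s\le\varepsilon$ we have $\mathcal W_2(\operatorname{Law}X_s,\mu)^2\le C\varepsilon m_2(\mu)$. So (5) applies to $\operatorname{Law}X_s$. With (4), this gives $\mathbb E\pi_s(\zeta_R)=\mathbb E\zeta_R(X_s)\le e^{\beta\varepsilon}\mu(\zeta_R)$, which proves (S1).

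The initial displacement changes $\varphi$ by $\varepsilon\mu(\mathsf n\cdot\nabla\delta\varphi)+O(\varepsilon^2)$. By (26), this produces the term $H$. Next apply Itô's formula to the cylindrical part of $\varphi$ using (2), and use $\mathbb E\pi_s(w_i)=\mathbb Ew_i(X_s)$ for the linear part. The resulting drift is bounded by $C_\varphi(m_2(\pi_s)+m_2(\mu))$, which proves (S2).

Now let $(\varepsilon,t,\mu)\to(0,t_0,\mu_0)$ along a sequence, with arbitrary $a$, $\mathsf n$ and $s\le\varepsilon$. By (2), $\pi_s(e)\to\mu_0(e)$ in probability for $e\in C_c^\infty$. Also $\mathbb E\pi_s(\zeta_R)\to0$ as $R\to\infty$, uniformly along the sequence. Hence $\pi_s\to\mu_0$ in probability in $\mathcal P_2$, and $m_2(\pi_s)$ is uniformly integrable. By (A1), the drift is equicontinuous in time and measure over all the frozen coefficients involved. We may therefore evaluate it at $(t,\mu)$, with an error $o(1)$ that is uniform in $a$ and $\mathsf n$. Since $\mathcal H[\varphi]$ is continuous, (S3) follows.

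Define $u_\varepsilon(t,\cdot)=G$ for $t>T-\varepsilon$, and $u_\varepsilon(t,\cdot)=\mathcal S_\varepsilon u_\varepsilon(t+\varepsilon,\cdot)$ otherwise. If $G\le\varphi+\mu(w)$ for a time-independent test function $\varphi$, induction with (S1) and (S2) gives
$$u_\varepsilon(t,\mu)\le\varphi(\mu)+e^{\beta(T-t)}\big(\mu(w)+C_\varphi(T-t)m_2(\mu)\big). \tag{27}$$
There is a symmetric lower bound. Taking $\varphi=0$ and $w=L\zeta_0$ gives $|u_\varepsilon|\le Cm_2$.

**The limit.** Let $\overline u$ and $\underline u$ be the upper and lower limits of $u_\varepsilon(t',\mu')$ as $(\varepsilon,t',\mu')\to(0,t,\mu)$. We show that $\overline u$ is a subsolution with $\overline u(T,\cdot)\le G$.

Fix $(t_0,\mu_0)$ and a sequence $(\varepsilon_i,t_i,\mu_i)$ realizing $\overline u(t_0,\mu_0)$. Choose a weight $w=\sum_jj\zeta_{R_j}$ with $\mu_i(w)\le1$ for all $i$. The sublevel sets of $\mu(w)$ are compact, and $m_2\le C_\eta+\eta\mu(w)$ for every $\eta>0$. Choose $(e_j)\subset C_c^\infty$ separating measures, and put
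$$N_J(\mu)=\sum_{j\le J}\big(\mu(e_j)-\mu_0(e_j)\big)^4.$$

Suppose $t_0=T$. The set $\{G-\eta\mu(w)\ge G(\mu_0)+\eta\}$ is compact and does not contain $\mu_0$. So $G\le G(\mu_0)+\eta+JN_J+\eta\mu(w)$ for large $J$. Then (27) gives $\overline u(T,\mu_0)\le G(\mu_0)+2\eta$. Let $\eta\to0$.

Suppose $t_0<T$ and $\overline u-\varphi$ has a global maximum at $(t_0,\mu_0)$. Put $\varphi_J=\varphi+(t-t_0)^4+N_J$. Choose points that maximize $u_{\varepsilon_i}-\varphi_J-\eta e^{-\beta t}\mu(w)$ to within $\varepsilon_i^2$. They form a relatively compact sequence. Comparison with $(t_i,\mu_i)$ shows that any limit point $(s,\nu)$ satisfies
$$(s-t_0)^4+N_J(\nu)+\eta e^{-\beta T}\nu(w)\le\eta .$$
For small $\eta$ we have $s<T$, and (S1) and (S3) give $(\partial_t\varphi_J+\mathcal H[\varphi_J])(s,\nu)\ge0$.

All these $\nu$ lie in the compact set $\{\nu(w)\le e^{\beta T}\}$. Letting $\eta\to0$ gives the same inequality at a point $(t_0,\nu_J)$ with $N_J(\nu_J)=0$. There the first and second derivatives of the quartic terms vanish, so the inequality holds for $\varphi$. Finally $\nu_J\to\mu_0$ as $J\to\infty$. Thus $\overline u$ is a subsolution.

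Symmetrically, $\underline u$ is a supersolution with $\underline u(T,\cdot)\ge G$. Theorem 1 gives $\overline u\le\underline u$. Hence $u_\varepsilon$ converges to a continuous solution, which is unique by Theorem 1. ∎

## 6. The value function: proof of Theorem 4

Under a reference probability $\mathbb Q$, let $W^1$ and $Y$ be Brownian motions, independent of each other and of $X_0$. Given a $Y$-progressive control $\mathbf a$, solve
$$dX=(b-\tau h)\,ds+\sigma\,dW^1+\tau\,dY.$$
By (A1) and (A2), these coefficients are locally Lipschitz with linear growth. The stochastic exponential of $\int h\cdot dY$ is a martingale by linear growth, and it defines $\mathbb P^{\mathbf a}$. Under $\mathbb P^{\mathbf a}$, equation (1) holds. For $X_0=x$, uniformly in $\mathbf a$,
$$\mathbb E^{\mathbf a}\sup_s|X_s|^4\le C\langle x\rangle^4,\qquad\mathbb E^{\mathbf a}|X_s-X_{s'}|^2\le C\langle x\rangle^2|s-s'|. \tag{28}$$

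Let $\mathsf j(x,\mathbf a)$ be the cost from $X_0=x$. Then $|\mathsf j|\le C\langle x\rangle^2$, and the cost from $\mu$ is $\mu(\mathsf j(\cdot,\mathbf a))$.

Give the controls the separable topology of convergence in $ds\otimes\mathbb Q$-measure. The cost is continuous in $\mathbf a$. Indeed, if controls converge, then the signals converge uniformly in probability, by localization and Gronwall's lemma. The densities then converge in probability, and hence in $L^1(\mathbb Q)$ by Scheffé's lemma. The bound (28) supplies the required uniform integrability.

Let $\mathcal A_n$ be the set of controls with $n$ steps of length $\varepsilon$, each action being a Borel function of the past of $Y$. Let $\mathsf j_n$ be the cost with the time integral replaced by its left Riemann sum. It is continuous on $\mathcal A_n$ by the same argument. Put $\Xi_n(\mu)=\inf_{\mathcal A_n}\mu(\mathsf j_n(\cdot,\mathbf a))$.

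A control in $\mathcal A_{n+1}$ consists of a first action $a$ and a continuation $\mathbf a^Y\in\mathcal A_n$ that depends measurably on $Y|_{[0,\varepsilon]}$. Conditioning at time $\varepsilon$ shows that its cost is
$$\varepsilon F^a(\mu)+\mathbb E\,\pi_\varepsilon\big(\mathsf j_n(\cdot,\mathbf a^Y)\big).$$
So $\Xi_{n+1}\ge\mathcal S_\varepsilon\Xi_n$. For the reverse inequality, let $\mathbf a^Y$ be the first member of a countable dense subset of $\mathcal A_n$ that is $\eta$-optimal for $\pi_\varepsilon$, and let $\eta\to0$. Thus $\Xi_n=u_\varepsilon(t,\cdot)$ when $\varepsilon=(T-t)/n$.

By (28) and the continuity of $\mathsf f$, the Riemann-sum error tends to zero uniformly over $\mathcal A_n$. Dyadic step controls are dense among all controls [K, Lemma 3.2.6]. Hence $\Xi_n(\mu)$ converges to the value of the control problem along powers of two. By Section 5, it also converges to $u(t,\mu)$. ∎

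## 7. Nondegeneracy is needed when $H\neq0$

Take $d=1$, $\theta=0$, $F=0$, $\lambda=0$ and $H(p)=-|p|$. Let $u$ be the indicator of the closed set of Dirac masses, and let
$$v(t,\mu)=\Big(1-(T-t)-\iint|x-x'|\,\mu(dx)\mu(dx')\Big)^+ .$$

For $\mathsf n\in C_c^\infty$ and small $s\ge0$, the function $u$ is constant along $(t+s,(\mathrm{id}+s\mathsf n)_\#\mu)$. At a maximum of $u-\varphi$, this gives $\partial_t\varphi+\mu(\mathsf n\nabla\delta\varphi)\ge0$. Taking the infimum over $|\mathsf n|\le1$ shows that $u$ is a subsolution.

Let $X$ be the quantile function of $\mu$ on $(0,1)$, and let $\varsigma(y)=\operatorname{sgn}(y-\frac12)$. The double integral increases at unit rate along $\operatorname{Law}(X+s\varsigma)$, so $v$ is constant along $(t+s,\operatorname{Law}(X+s\varsigma))$. At a minimum of $v-\varphi$, this gives
$$\partial_t\varphi-\mu(|\nabla\delta\varphi|)\le\partial_t\varphi+\mathbb E[\varsigma\,\nabla\delta\varphi(X)]\le0 .$$
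So $v$ is a supersolution.

We have $u(T,\cdot)\le v(T,\cdot)$, but $u(t,\delta_0)=1>v(t,\delta_0)$ for $t<T$. Thus comparison for semicontinuous solutions fails.
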